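# Beyond equality in the uncertainty principle for the short-time Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a locally compact Abelian group, the support of a nonzero short-time Fourier transform $V_gf$ has measure $s\ge1$, and Nicola determined the pairs with $s=1$. We treat every finite value of $s$. We prove that $f$ and $g$ are linear combinations of at most $s^C$ time-frequency shifts of one extremal function, where $C$ is absolute. We also show that $s<2$ forces $s\in\{1,3/2\}$, and we classify the pairs with $s=3/2$. Finally, the finite values of $s$ form a well-ordered set of rationals whose least limit point is $3$. The main new tool is a polynomial Freiman–Ruzsa theorem for sums of dilates that is uniform over all finite Abelian groups.

## 1. Introduction

Let $G$ be a locally compact Abelian (LCA) group. Give $P=G\times\widehat G$ the product of Plancherel-dual Haar measures. We write $|\cdot|$ for this measure and $\#$ for cardinality. For nonzero $f,g\in L^2(G)$ put
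$$\pi(x,\xi)g(y)=\xi(y)g(y-x),\qquad V_gf(z)=\langle f,\pi(z)g\rangle,$$
$$S=S(f,g)=\{z\in P:V_gf(z)\neq0\},\qquad s=s(f,g)=|S|.$$
For finite $G$ we have $s=\#S/\#G$.

### Known results

One always has $s\ge1$; see Krahmer, Pfander and Rashkov [3] for finite groups and [2] in general. Nicola determined the cases of equality on $\mathbb Z_N$ in [1], and then on all LCA groups in [2].

Call $\varphi$ *extremal* if $s(\varphi,\varphi)=1$. By [2], the extremals are the nonzero multiples of translates of second-degree characters of compact open subgroups, extended by zero. Moreover, $s(f,g)=1$ exactly when $f$ and $g$ are multiples of time-frequency shifts of one extremal. See also [7] for local fields. On $\mathbb R^d$, $s$ is always infinite, as shown by Janssen [5] and Jaming [6].

There are related approximate results. Massoulié [8] studies near-equality in the Donoho–Stark inequality for the Fourier transform. On $\mathbb F_2^n$, inverse theorems from stabilizer testing give correlation with an extremal; see [9]. To my knowledge, [2] is the strongest previous result on the exact structure of pairs with small $s$ on general groups, and it concerns only $s=1$.

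### New results

Let $\sigma((x,\xi),(y,\eta))=\xi(y)\overline{\eta(x)}$, and let $H^\perp$ denote the annihilator of $H\le P$ under $\sigma$. A *Lagrangian* is a compact open subgroup $L$ with $L=L^\perp$; it has measure $1$. Let $n(f,g)$ be the least number of cosets of a single Lagrangian that cover $S$, or $\infty$ if there is no finite cover.

**Theorem 1 (structure).** *There is an absolute constant $C$ such that, for every LCA group $G$ and all nonzero $f,g\in L^2(G)$,*
$$s(f,g)\le n(f,g)\le s(f,g)^C.$$
*If $s<\infty$, there is one extremal $\varphi$ such that each of $f,g$ is a linear combination of at most $s^C$ orthogonal time-frequency shifts of $\varphi$.*

Conversely, if $f$ and $g$ are combinations of $a$ and $b$ shifts of one extremal, then $s\le ab$ by sesquilinearity. So Theorem 1 characterizes the pairs with $s<\infty$. The case $s=1$ recovers the coset structure found in [1, 2].

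**Theorem 2 (sharp gaps).** *If $s(f,g)<2$, then $s(f,g)\in\{1,\frac32\}$. Moreover, $s(f,g)=\frac32$ if and only if*
$$f=c_1(\varphi+tW\varphi),\qquad g=c_2\,\pi(\mu)(\bar t\varphi-W\varphi),$$
*where:*

- *$\varphi$ is a unit joint eigenvector of $\pi(L)$ for a Lagrangian $L$, and hence is extremal;*
- *$W$ is a unimodular multiple of some $\pi(w)$, with $w\notin L$, $2w\in L$ and $W^2\varphi=\varphi$;*
- *$\mu\in P$, $c_1,c_2,t\in\mathbb C\setminus\{0\}$ and $t^4\ne1$.*

*On a finite Abelian group of order $N\ge2$, the second smallest value of $\#\operatorname{supp}V_gf$ is exactly $3N/2$ for even $N$ and $2N$ for odd $N$.*

**Theorem 3 (the set of values).** *The finite values of $s$, over all LCA groups, form a well-ordered set of rational numbers whose least limit point is $3$. In particular, every value is followed by a gap that is independent of the group.*

Theorem 1 rests on the next result. Write $\mathbb H$ for Shannon entropy and $U_M$ for a uniform variable on $M$. The entropic Ruzsa distance is
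$$d[X;Y]=\mathbb H(X'-Y')-\tfrac12\mathbb H(X)-\tfrac12\mathbb H(Y),$$
where $X',Y'$ are independent copies of $X,Y$.

**Theorem 4.** *There is an absolute constant $C_0$ with the following property. Let $E$ be a finite Abelian group of exponent $q$, let $\Lambda=(\mathbb Z/q\mathbb Z)^\times$, and let $X$ be an $E$-valued random variable. Then some subgroup $M\le E$ satisfies*
$$d[X;U_M]\le C_0\,\mathbb E_{\lambda\in\Lambda}\,d[X;\lambda X].$$

Gowers, Green, Manners and Tao [11, Theorem 1.3] obtain the bound $O(q^3)\,d[X;X]$. This would give an exponent depending on the group in Theorem 1. They also prove $\mathbb H(X-aX')-\mathbb H(X)=O(1+\log|a|)\,d[X;X]$ for integers $a\ne0$. Combined with this, Theorem 4 improves their factor $q^3$ to $\log(2q)$.

Our proof follows the entropy method of [10, 11], with a different final step. The resulting constants $C_0$ and $C$ are very large, and we do not optimize them.

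## 2. Preliminaries

We use the following standard facts; see [2, 4].

- The function $V_gf$ is continuous and vanishes at infinity.
- The operator $\pi(z)\pi(w)$ is a unimodular multiple of $\pi(z+w)$, and $\pi(z)\pi(w)=\sigma(z,w)\pi(w)\pi(z)$. In particular, shifting $g$ translates $S$.
- The form $\sigma$ identifies $P$ with its dual. If $H$ is a compact open subgroup, so is $H^\perp$, and $|H||H^\perp|=1$.
- Moyal's identity holds: $\int V_{g_1}f_1\overline{V_{g_2}f_2}=\langle f_1,f_2\rangle\overline{\langle g_1,g_2\rangle}$.

Put $\mathcal FF(w)=\int F(z)\sigma(z,w)\,dz$. Replacing $f_2,g_2$ by $\pi(w)f_2,\pi(w)g_2$ in Moyal's identity gives
$$\mathcal F\big(V_{g_1}f_1\,\overline{V_{g_2}f_2}\big)=V_{f_2}f_1\,\overline{V_{g_2}g_1}.\tag{1}$$

Every compact open subgroup $I$ with $I\subset I^\perp$ lies in a Lagrangian. Indeed, adjoining an element of $I^\perp\setminus I$ preserves these properties and decreases the finite index $[I^\perp:I]$.

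The use of products such as $\Phi_c$ below goes back to [5, 6].

**Lemma 5.** *For $c\in P$, let $\Phi_c=V_gf\cdot\overline{V_{\pi(-c)f}\,g}$. Then $\mathcal F\Phi_c=\Phi_c$ and*
$$\{\Phi_c\neq0\}=X_c:=S\cap(c-S).$$
*If $c\in S+S$, then $|X_c|\ge1$, and equality implies that $X_c$ is a coset of a Lagrangian.*

*Proof.* The first claims follow from (1) and the identity $|\Phi_c(z)|=|V_gf(z)V_gf(c-z)|$. If $\Phi_c\ne0$, then
$$\|\Phi_c\|_\infty=\|\mathcal F\Phi_c\|_\infty\le\|\Phi_c\|_1\le|X_c|\,\|\Phi_c\|_\infty,$$
so $|X_c|\ge1$.

Suppose equality holds. By continuity, $|\Phi_c|=\|\Phi_c\|_1$ throughout the open set $X_c$, which is therefore also closed. For $w\in X_c$ we have $|\mathcal F\Phi_c(w)|=\|\Phi_c\|_1$, so $\Phi_c(z)\sigma(z,w)$ is constant in $z\in X_c$. Hence $\sigma(z-z',w-w')=1$ for all $z,z',w,w'\in X_c$.

The open subgroup $L$ generated by $X_c-X_c$ thus lies in the compact group $L^\perp$, and so $|L|\le1$. Since $X_c$ is closed, has measure $1$ and lies in a coset of $L$, it equals that coset, and $L=L^\perp$. ∎

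**Lemma 6.** *If $s<\infty$, then $S+S$ is compact and open, $|S+S|\le s^2$, and $n(f,g)<\infty$.*

*Proof.* The function $r=1_S*1_S$ is continuous and vanishes at infinity, being a convolution of two $L^2$ functions. We have $r(c)=|X_c|$ and $\int r=s^2$. By Lemma 5,
$$S+S=\{r>0\}=\{r\ge1\}.$$
This proves the first two claims.

The translation stabilizer $U$ of the nonempty compact open set $S+S$ is a compact open subgroup. So $U\cap U^\perp$ lies in a Lagrangian. Finitely many cosets of that Lagrangian cover the relatively compact set $S$. ∎

### Expansions adapted to a Lagrangian

Let $L$ be a Lagrangian. The operators $\theta\pi(l)$, with $|\theta|=1$ and $l\in L$, give a continuous representation of a compact Abelian group. They therefore have a unit joint eigenvector $\varphi$, say $\pi(l)\varphi=e(l)\varphi$.

Moyal's identity forces $|V_\varphi\varphi|=1_L$, so $\varphi$ is extremal. For $b\in P/L$, choose a representative $z_b$ and put $\varphi_b=\pi(z_b)\varphi$. These vectors are orthonormal, and they are complete by Moyal's identity. They satisfy $\pi(l)\varphi_b=e(l)\sigma(l,b)\varphi_b$.

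Write $f=\sum_{a\in A}\alpha_a\varphi_a$ and $g=\sum_{b\in B}\beta_b\varphi_b$, with $A,B\subset P/L$ and all coefficients nonzero. For $z\in P$ and $l\in L$,
$$|V_gf(z+l)|=|p_z(l)|,\qquad p_z(l)=\sum_{b\in B}\bar\beta_b\langle f,\pi(z)\varphi_b\rangle\,\sigma(b,l).\tag{2}$$
The characters $\sigma(b,\cdot)$ of $L$ are distinct, and the coefficient indexed by $b$ is nonzero exactly when $b+z\in A$. This has two consequences.

**(E1)** $S$ meets exactly the cosets in $A-B$.

**(E2)** If $H\supset L$ is a compact open subgroup and $A$ or $B$ lies in one coset of $H/L$, then $|V_gf|$ is $H^\perp$-periodic.

## 3. Proof of Theorem 2

Assume $s<2$, and let $r(c)=|X_c|$.

**Step 1: reduction to a finite group.** For $c,c'\in S+S$, the sets $X_c,X_{c'}\subset S$ have measure at least $1$, so they intersect. Hence $c-c'\in S-S$. It follows that $H=S-S$ satisfies $H-H\subset H$. So $H$ is an open subgroup, and it is compact by Lemma 6.

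Shift $g$ so that $0\in S$; then $S\subset H$. Since $\Phi_0$ is supported in $H$, the function $\Phi_0=\mathcal F\Phi_0$ is $H^\perp$-periodic. As $\Phi_0(0)\neq0$, we get $H^\perp\subset S\subset H$.

Choose a Lagrangian $L_1\supset H^\perp$; then $L_1\subset H$. By (E1) and (E2), $S$ is $H^\perp$-periodic. Let $D=|H|=[H:L_1]\in\mathbb N$, and let $T$ be the image of $S$ in $H/H^\perp$. Then
$$\#T=sD\le2D-1,\qquad\#(T-T)=D^2.$$
The image of $c\in H$ has $Dr(c)$ representations as an ordered sum of two elements of $T$.

**Step 2: $S$ contains a coset of a Lagrangian.** Suppose not. By Lemma 5, each element of $T+T$ then has at least $D+1$ representations. Ruzsa's inequality $\#T\,\#(T-T)\le(\#(T+T))^2$ (see [14]) gives
$$D^2(D+1)^2\le(\#T)^3\le(2D-1)^3.$$
This is impossible, because
$$D^2(D+1)^2-(2D-1)^3=(D^2-3D+1)^2+2D^2>0.$$
After shifting $g$ again, we have $H^\perp\subset L\subset S\subset H$ for a Lagrangian $L$.

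**Step 3: the remaining cosets.** For $u\in H/L$ put $m(u)=|S\cap u|\in D^{-1}\mathbb Z$. If $m(u)>0$, then $u\subset S+S$ because $L\subset S$. Hence
$$(m*m)(u)=\int_u r\ge1\qquad\text{whenever }m(u)>0.\tag{3}$$
Since $\sum m*m=s^2<4$, the set $S$ meets at most three cosets of $L$. These generate $H/L$, which has order $D$.

Suppose $S$ meets three cosets $0,u,v$, with $m(u)\le m(v)$. Then $m(u)<\frac12$, and
$$(m*m)(u)=2m(u)+1_{\{2v=u\}}m(v)^2.$$
By (3), $u=2v$. So $v$ has order $D\ge3$.

- If $D=3$, then $m(u)=m(v)=\frac13$ and $(m*m)(u)=\frac79$. This contradicts (3).
- If $D\ge4$, then $3v$ is a sum of two elements of $\{0,u,v\}$ only as $u+v$ or $v+u$. Any $c\in(S\cap u)+(S\cap v)$ then has $r(c)\le2m(u)<1$. This contradicts Lemma 5.

Suppose $S$ meets exactly two cosets $0,u$. If $2u\ne0$, any $c\in(S\cap u)+(S\cap u)$ has $r(c)\le m(u)<1$, again a contradiction. So $2u=0$, $D=2$, $m(u)=\frac12$ and $s=\frac32$.

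If $S$ meets only one coset, then $s=1$.

**Step 4: classification.** Let $s=\frac32$. By (E1), $A-B=\{0,u\}$. By (E2), neither $A$ nor $B$ is a singleton, so $A=B$ is a coset of $\{0,u\}$. Replacing $\varphi$ by a shift, we may assume $A=B=\{0,u\}$.

Choose $w\in u$. Since $2w\in L$, some unimodular multiple $W$ of $\pi(w)$ satisfies $W^2\varphi=\varphi$. Write $f=\alpha_0\varphi+\alpha_1W\varphi$ and $g=\beta_0\varphi+\beta_1W\varphi$.

The character $\sigma(\cdot,w)$ takes each of the values $\pm1$ on half of $L$. So $V_gf$ vanishes outside $L\cup(w+L)$, and this set splits into four pieces of measure $\frac12$ on which $|V_gf|$ equals
$$|\alpha_0\bar\beta_0\pm\alpha_1\bar\beta_1|,\qquad|\alpha_1\bar\beta_0\pm\alpha_0\bar\beta_1|.$$

Shift $g$ by a zero of $V_gf$ in $H$. This keeps $g$ in the plane spanned by $\varphi$ and $W\varphi$, and makes it orthogonal to $f$. Up to scalars, $f=\varphi+tW\varphi$ and $g=\bar t\varphi-W\varphi$. The four values become
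$$0,\quad2|t|,\quad|t^2-1|,\quad|t^2+1|.$$
Exactly one vanishes if and only if $t\ne0$ and $t^4\ne1$. The same computation proves the converse.

Finally, let $\#G=N\ge2$. Then $P/L$ has order $N$, so a suitable $w$ exists exactly when $N$ is even. The value $s=2$ is always attained, by $f=\delta_0$ and $g=\delta_0+\delta_x$ with $x\neq0$. ∎

## 4. Proof of Theorem 4

Notation in this section is local. We may assume $q\ge2$. Write $\mathbb I$ for mutual information. Besides the basic Shannon inequalities, we use these standard facts [10, 12].

- The distance $d$ is symmetric and satisfies the triangle inequality, and $|\mathbb H(X)-\mathbb H(Y)|\le2d[X;Y]$.
- If $d[X;X]=0$, then $X$ is uniform on a coset of a subgroup.
- For independent $X,Y,Z$, we have $\mathbb H(X+Y+Z)-\mathbb H(X+Y)\le\mathbb H(Y+Z)-\mathbb H(Y)$.

### 4.1. Invariant ensembles

An *ensemble* $\mathbf X$ is a random probability distribution on $E$ taking finitely many values. We realize it as the conditional law of a variable $X$ given a finite-valued *label*.

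Let $d(\mathbf X,\mathbf Y)$ be the expected distance between independently chosen members of two ensembles. It satisfies the triangle inequality. A single distribution counts as a constant ensemble. Put $\delta(\mathbf X)=d(\mathbf X,\mathbf X)$.

Call $\mathbf X$ *invariant* if its law is preserved by dilation by every $\lambda\in\Lambda$. For a distribution $U$, the orbit $\{\lambda U\}$ with $\lambda$ uniform is invariant. Its $\delta$ equals
$$\Delta(U):=\mathbb E_\lambda\, d[U;\lambda U].$$

Fix an invariant ensemble $\mathbf X$ and write $\delta=\delta(\mathbf X)$. Take independent copies $X_i$, each with its own label. **Entropies involving such copies are always conditioned on all their labels.** By invariance, these entropies do not change when each $X_i$ is replaced by $u_iX_i$ with $u_i\in\Lambda$.

Put $S_m=X_1+\dots+X_m$ and $h_m=\mathbb H(S_m)$. The sequence $h_m$ is nondecreasing and concave. Since $-1\in\Lambda$, we have $h_2-h_1=\delta$.

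Let $\mathbf S_m$ be the ensemble of laws of $S_m$ given the labels. For $m\ge2$, let $\mathbf F_m$ be the ensemble of laws of $X_m$ given $S_m$ and the labels. Both are invariant, because both constructions commute with dilations. We have
$$\delta(\mathbf S_m)=h_{2m}-h_m\le m\delta,\qquad\mathbb H(X_m\mid S_m)=h_1+h_{m-1}-h_m\ge h_1-\delta.$$
Also,
$$d(\mathbf X,\mathbf S_m)\le h_{m+1}-h_1\le m\delta,\qquad d(\mathbf X,\mathbf F_m)\le h_2-h_1+\tfrac12\delta=\tfrac32\delta.\tag{4}$$

### 4.2. Three lemmas

The first is a form of the fibring inequality of [10, 11].

**Lemma 7.** *Take further independent copies $X_i'$, with partial sums $S_j'$. Let $R=(X_i+X_i')_{i\le m}$ and $I_m=\mathbb I(R:S_m\mid S_m+S_m')$. Then*
$$I_m+\delta(\mathbf S_m)+\sum_{j=2}^m\delta(\mathbf F_j)\le m\delta.$$

*Proof.* By the chain rule,
$$mh_2=\mathbb H(R)=h_{2m}+I_m+\mathbb H(R\mid S_m,S_m').$$
Expand the last term by revealing the coordinates of $R$ in decreasing order. At coordinate $j$, condition further on all $X_i,X_i'$ with $i>j$. This gives
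$$\mathbb H(R\mid S_m,S_m')\ge\sum_{j=2}^m\mathbb H(X_j+X_j'\mid S_j,S_j')=\sum_{j=2}^m\big(\delta(\mathbf F_j)+h_1+h_{j-1}-h_j\big).$$
The $h$-terms on the right sum to $mh_1-h_m$, and the claim follows. ∎

The next lemma is where dilation invariance is essential: its bound does not depend on the coefficients.

**Lemma 8.** *For all integers $c_1,\dots,c_m$,*
$$\mathbb H\Big(\sum_ic_iX_i\Big)\le h_m+5\delta(\mathbf S_m).$$

*Proof.* Modulo an odd prime power, every residue is a sum of two units. Modulo a power of $2$, every even residue is. By the Chinese remainder theorem, $c$ or $c-1$ is a sum of two units modulo $q$, for every integer $c$. Hence
$$W:=\sum_ic_iX_i=W_1+W_2+W_3,$$
where each $W_t$ is a combination of the $X_i$ with coefficients in $\Lambda\cup\{0\}$.

Let $Q_1,Q_2,Q_3$ be fresh independent copies of $S_m$, and let $Q$ be their sum. By invariance, $\mathbb H(W_t+Q_t)\le h_{2m}$. By data processing,
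$$\mathbb H(W+Q)-\mathbb H(Q)=\mathbb I\big(W+Q:(X_i)_i\big)\le\mathbb I\big((W_t+Q_t)_t:(X_i)_i\big)\le3(h_{2m}-h_m).$$
Finally, $\mathbb H(W)\le\mathbb H(W+Q)$, and concavity gives $\mathbb H(Q)=h_{3m}\le h_m+2(h_{2m}-h_m)$. ∎

The third lemma is a version of Tao's entropic Balog–Szemerédi–Gowers lemma [12].

**Lemma 9.** *Let $A,B$ be jointly distributed in $E$. Write $A_b=(A\mid B=b)$ and $B_a=(B\mid A=a)$. For every $\lambda\in\Lambda$,*
$$\mathbb E_{(a,b)\sim(A,B)}\,d[A_b;\lambda B_a]\le3\mathbb H(A-\lambda B)-\tfrac32\mathbb H(A)-\tfrac32\mathbb H(B)+4\,\mathbb I(A:B).$$

*Proof.* Replacing $B$ by $\lambda B$, assume $\lambda=1$. Put $I=\mathbb I(A:B)$. Given $(A,B)=(a,b)$, draw $A'\sim A_b$ and $B'\sim B_a$ independently. The pairs $(A',B)$ and $(A,B')$ have the law of $(A,B)$, and
$$\mathbb H(A,B,A',B')=2\mathbb H(A)+2\mathbb H(B)-3I.$$
Each of the tuples $(A'-B,A-B,A-B')$ and $(A',B')$ determines $A'-B'$. Together they determine all four variables. Submodularity therefore gives
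$$\mathbb H(A'-B')\le3\mathbb H(A-B)-\mathbb H(A)-\mathbb H(B)+3I.$$
The expectation in the statement equals $\mathbb H(A'-B'\mid A,B)-\frac12\mathbb H(A)-\frac12\mathbb H(B)+I$, so the bound follows. ∎

### 4.3. The decrement

Fix the absolute constants
$$J=400,\qquad k=2^J,\qquad\nu=2^k,\qquad\varepsilon=1/(Jk\nu).$$

**Proposition 10.** *For every invariant ensemble $\mathbf X$, there is an invariant ensemble $\mathbf X'$ with*
$$\delta(\mathbf X')\le(1-\varepsilon)\delta(\mathbf X),\qquad d(\mathbf X,\mathbf X')\le14\nu\,\delta(\mathbf X).$$

*Proof.* If $\delta=0$, take $\mathbf X'=\mathbf X$. Let $\delta>0$. By (4), we are done unless $\delta(\mathbf S_m)$ and $\delta(\mathbf F_m)$ exceed $(1-\varepsilon)\delta$ for all $2\le m\le\nu$. Assume that they do. Lemma 7 gives
$$\delta(\mathbf S_m)\le2\delta,\qquad I_m\le\frac{\delta}{Jk}\qquad(2\le m\le\nu).\tag{5}$$

*Nearly independent half-sums.* Take independent copies $Y_\omega$ of the ensemble variable, indexed by $\omega\in\{0,1\}^k$. Put
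$$Z=\sum_\omega Y_\omega,\qquad Z_i=\sum_{\omega_i=1}Y_\omega.$$
Pair the vertices of the cube along direction $i$. Every $Z_{i'}$ with $i'\ne i$ is a function of the pair sums. Hence
$$\mathbb I\big(Z_i:(Z_{i'})_{i'\ne i}\mid Z\big)\le I_{\nu/2}\le\frac\delta{Jk}.\tag{6}$$

*A scale with little growth.* Choose $\lambda_1,\dots,\lambda_k\in\Lambda$ uniformly, independently of each other and of everything else. Let $\Omega$ consist of $Z$, the labels and all the $\lambda_i$. Put
$$T_\ell=\sum_{i\le\ell}\lambda_iZ_i,\qquad e_j=\mathbb H(T_{2^j}\mid\Omega).$$
By (5),
$$e_0=2h_{\nu/2}-h_\nu=h_\nu-2\delta(\mathbf S_{\nu/2})\ge h_\nu-4\delta.$$
For fixed $\lambda_i$, the variable $T_k$ is an integer combination of the $Y_\omega$. So Lemma 8 and (5) give $e_J\le h_\nu+10\delta$. Thus some $0\le j<J$ satisfies
$$e_{j+1}-e_j\le14\delta/J.$$

Let $\ell=2^j$, $A=T_\ell$ and $B=T_{2\ell}-T_\ell$. By symmetry, $\mathbb H(A\mid\Omega)=\mathbb H(B\mid\Omega)=e_j$. Since the $\lambda_i$ are uniform, $\mathbb H(A-\lambda B\mid\Omega)=e_{j+1}$ for every fixed $\lambda\in\Lambda$. The chain rule and (6) give
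$$\mathbb I(A:B\mid\Omega)\le\sum_{i=\ell+1}^{2\ell}\mathbb I\big(Z_i:(Z_{i'})_{i'<i}\mid Z\big)\le\delta/J.$$

*The new distribution.* Sample $(\Omega,A,B)$. Let $U$ be the conditional law of $A$ given the sampled $(\Omega,B)$. Let $W$ be the conditional law of $B$ given the sampled $(\Omega,A)$. Applying Lemma 9 conditionally on $\Omega$, we get
$$\mathbb E\,d[U;\lambda W]\le46\delta/J\qquad(\lambda\in\Lambda).$$
The triangle inequality gives $d[U;\lambda U]\le d[U;\lambda'W]+d[U;\lambda^{-1}\lambda'W]$. Averaging over $\lambda,\lambda'\in\Lambda$ yields
$$\mathbb E\,\Delta(U)\le92\delta/J=0.23\,\delta.$$

Next we bound the distance from $\mathbf X$. By (6),
$$\mathbb H(A\mid B,\Omega)\ge\mathbb H\big(Z_1\mid Z,(Z_i)_{i\ne1}\big)\ge e_0-\delta\ge h_1-5\delta.$$
For a fresh copy $X_0$, Lemma 8 gives
$$\mathbb H(X_0-A\mid B,\Omega)\le h_{\nu+1}+5\delta(\mathbf S_{\nu+1})\le h_1+(6\nu+5)\delta.$$
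Therefore $\mathbb E\,d(\mathbf X,U)\le(6\nu+8)\delta\le7\nu\delta$.

Since $0.46+0.5<1$, Markov's inequality provides a value of $U$ with both $\Delta(U)\le\delta/2$ and $d(\mathbf X,U)\le14\nu\delta$. Let $\mathbf X'$ be its orbit. Then $\delta(\mathbf X')=\Delta(U)$, and $d(\mathbf X,\mathbf X')=d(\mathbf X,U)$ by the invariance of $\mathbf X$. ∎

### 4.4. Conclusion

Let $\mathbf X_0$ be the orbit of $X$, so that $d(X,\mathbf X_0)=\delta(\mathbf X_0)=\Delta(X)$. Iterating Proposition 10 gives ensembles $\mathbf X_t$ with
$$\delta(\mathbf X_t)\le(1-\varepsilon)^t\Delta(X),\qquad d(X,\mathbf X_t)\le C_1\Delta(X),\qquad C_1=1+14\nu/\varepsilon.$$
By the triangle inequality, a random member $U$ of $\mathbf X_t$ satisfies $\mathbb E\,d[U;U]\le2\delta(\mathbf X_t)$. By Markov's inequality, some member $U_t$ satisfies both
$$d[U_t;U_t]\le6\delta(\mathbf X_t),\qquad d[X;U_t]\le3C_1\Delta(X).$$

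The distributions on $E$ form a compact set on which $d$ is continuous. A limit point of $(U_t)$ has self-distance zero, so it is uniform on a coset of a subgroup $M$. Since $d$ is translation invariant, $d[X;U_M]\le3C_1\Delta(X)$. This proves Theorem 4. ∎

## 5. Proof of Theorem 1

Clearly $s\le n(f,g)$. Assume $s<\infty$.

**Step 1: a self-dual function on a finite group.** By Lemma 6, $S$ meets finitely many cosets of some Lagrangian $L_0$. They generate a subgroup $\Gamma\le P/L_0$. Let $H\le P$ be the preimage of its finite torsion subgroup $\Gamma_{\rm tor}$. Then $H$ is compact and open, and $H^\perp\subset L_0\subset H$.

Order $\Gamma/\Gamma_{\rm tor}\cong\mathbb Z^e$ lexicographically, and choose $a\in S$ with maximal image. If $z,z'\in S$ and $z+z'=2a$, then both have the same image as $a$. Hence $\Phi=\Phi_{2a}$ is supported in $a+H$. Also $\Phi(a)\ne0$.

Put $\Psi(h)=\Phi(a+h)\sigma(h,a)$ for $h\in H$. The identity $\mathcal F\Phi=\Phi$ gives
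$$\Psi(y)=\int_H\Psi(h)\sigma(h,y)\,dh\qquad(y\in H).$$
So $\Psi$ descends to $E=H/H^\perp$. This group has order $D^2$, where $D=|H|\in\mathbb N$, and $\sigma$ is nondegenerate on it. On $E$ we have
$$\Psi=\widehat\Psi,\qquad\text{where }\widehat F(y)=\frac1D\sum_{h\in E}F(h)\sigma(h,y).\tag{7}$$
Let $Y\subset E$ be the support of $\Psi$. Its preimage in $H$ is $X_{2a}-a$. Lemmas 5 and 6 give
$$D\le\#Y\le sD,\qquad\#(Y+Y)\le s^2D.$$

**Step 2: Galois conjugation controls dilates.** Let $q$ be the exponent of $E$, and let $\zeta=e^{2\pi i/q}$. Equation (7), together with vanishing outside $Y$, is a linear system over $\mathbb Q(\zeta)$. No coordinate in $Y$ vanishes identically on its solution space. As $\mathbb Q(\zeta)$ is infinite, there is a solution $\Psi_1$ with values in $\mathbb Q(\zeta)$ and support exactly $Y$.

For $\lambda\in(\mathbb Z/q\mathbb Z)^\times$, apply the automorphism $\zeta\mapsto\zeta^\lambda$ to $\Psi_1$. We obtain a function $\Psi_\lambda$ with support $Y$ and $\Psi_\lambda(y)=\widehat{\Psi_\lambda}(\lambda y)$. So $\widehat{\Psi_\lambda}$ has support $\lambda Y$.

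For $t\in Y-\lambda Y$, consider the convolution
$$F=\Psi_1*\big(\sigma(\cdot,-t)\Psi_\lambda\big).$$
It is supported in $Y+Y$, and $\widehat F$ has the nonempty support $Y\cap(t+\lambda Y)$. The Donoho–Stark inequality $\#\operatorname{supp}F\cdot\#\operatorname{supp}\widehat F\ge\#E$ gives
$$\#\big(Y\cap(t+\lambda Y)\big)\ge D/s^2.$$
These cardinalities sum over $t$ to $(\#Y)^2$. Hence
$$\#(Y-\lambda Y)\le s^3\,\#Y,$$
and so $d[U_Y;\lambda U_Y]\le3\log s$ for every unit $\lambda$.

**Step 3: covering by cosets of a subgroup.** Put $\kappa=s^{3C_0}$. Theorem 4 gives $M'\le E$ with $d[U_Y;U_{M'}]\le\log\kappa$. In particular, $|\log(\#M'/\#Y)|\le2\log\kappa$. Since
$$d[U_Y;U_{M'}]=\mathbb H(U_Y\bmod M')+\tfrac12\log(\#M'/\#Y),$$
we get $\mathbb H(U_Y\bmod M')\le2\log\kappa$. So some coset of $M'$ contains at least $\kappa^{-2}\#Y$ points of $Y$.

Let $M\le H$ be the preimage of $M'$. Then $|M|\le\kappa^2s$, and some set $S_0=S\cap(x+M)$ has measure at least $\kappa^{-2}$.

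Let $z_1,\dots,z_m\in S$ represent the cosets of $M$ that meet $S$. The sets $z_j+S_0$ are disjoint subsets of $S+S$. By Lemma 6,
$$m\le\kappa^2s^2.$$

**Step 4: passing to a Lagrangian.** For $w\in M^\perp$,
$$p(w):=\Phi(a+w)=\sum_{j=1}^m\sigma(z_j,w)\int_{z_j+M}\Phi(z)\sigma(z,a)\,dz.$$
Thus $p$ is a nonzero combination of at most $m$ characters of $M^\perp$. With respect to Haar probability measure, $\|p\|_\infty^2\le m\|p\|_2^2$. So $p$ is nonzero on at least a fraction $1/m$ of $M^\perp$, and
$$|S\cap(a+M^\perp)|\ge\frac1{m|M|}.$$

This set lies in at most $m$ cosets of $I=M\cap M^\perp$. Therefore $|I|\ge1/(m^2|M|)$, that is, $[M:I]\le m^2|M|^2$. Since $I\subset I^\perp$, some Lagrangian $L$ contains $I$. The number of cosets of $L$ meeting $S$ is at most
$$m\,[M:I]\le m^3|M|^2\le s^8\kappa^{10}=s^{8+30C_0}.$$
This proves the inequality with $C=8+30C_0$.

Finally, expand $f$ and $g$ in the basis adapted to $L$. By (E1), $\#A,\#B\le\#(A-B)\le s^C$. ∎

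## 6. Proof of Theorem 3

We use a theorem of Evertse [13]. For nonzero complex $a_1,\dots,a_j$, consider the solutions of $a_1\zeta_1+\dots+a_j\zeta_j=1$ in roots of unity for which no nonempty subsum vanishes. Their number is bounded in terms of $j$ alone.

**Lemma 11.** *Let $p$ be a nonzero combination of at most $k$ characters of a compact Abelian group. Up to a null set, its zero set is a union of $O_k(1)$ cosets of open subgroups, on each of which $p$ vanishes identically.*

*Proof.* The characters generate a group $\mathbb Z^e\times F$ with $F$ finite. So $p$ factors through the quotient $\mathbb T^e\times\widehat F$. Write $p=\sum_{\gamma\in\mathbb Z^e}\gamma\,p_\gamma$, where each $p_\gamma$ involves only characters in $F$. A nonzero trigonometric polynomial on $\mathbb T^e$ vanishes only on a null set. Hence the zero set of $p$ agrees almost everywhere with the common zero set of the $p_\gamma$.

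At a common zero $x$, split each sum $p_\gamma(x)$ into minimal vanishing subsums. Divide each subsum by the negative of one of its terms and apply Evertse's theorem. There are then $O_k(1)$ possibilities for the partition together with the ratios $\psi(x)/\psi'(x)$ of characters within each block. Prescribing these ratios defines a coset of an open subgroup on which every $p_\gamma$ vanishes. ∎

**Rationality and well-ordering.** Suppose $s\le K$. By Theorem 1, (2) and Lemma 11,
$$s=\sum_{j=1}^n\big(1-|Z_j|\big),\qquad n\le K^C,$$
where each $Z_j$ is a union of $O_K(1)$ cosets of open subgroups of a Lagrangian. So $s$ is rational.

Take any bounded sequence of values $s_i$. Pass to a subsequence on which $n$ and the numbers of cosets are constant, and each subgroup index is constant or tends to infinity. In each $Z_j$, the union of the cosets of constant index has only finitely many possible measures. So we may assume these measures are constant too.

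The remaining cosets have total measure $o(1)$, and they can only decrease $s_i$. Hence there is $s_*$ with $s_i\le s_*$ and $s_i\to s_*$ along the subsequence. A strictly decreasing sequence has no such subsequence. This proves well-ordering.

**The number $3$ is a limit point.** On $\mathbb Z_N$ with $N\ge3$, take $f=\delta_0+\delta_1$ and $g=\delta_0-\delta_1$. The rows $x=\pm1$ of $V_gf$ each have $N$ nonzero entries. The row $x=0$ has $N-1$, and all other rows vanish. So $s=3-1/N$.

**There is no smaller limit point.** Let $s_i=s(f_i,g_i)$ be distinct and convergent. By Theorem 1, there are adapted expansions whose index sets $A_i,B_i\subset P_i/L_i$ have bounded size. Pass to a subsequence on which these sizes are constant, and enumerate the elements. By a diagonal argument, assume that each integer linear relation among them either holds for all large $i$ or fails for all large $i$.

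Let $\Gamma$ be the finitely generated Abelian group with one generator for each enumerated element, subject to the relations that eventually hold. For large $i$ there is a natural homomorphism $\Gamma\to P_i/L_i$. Each fixed nonzero element of $\Gamma$ eventually has nonzero image.

Let $H_i\le P_i$ be the preimage of the image of $\Gamma_{\rm tor}$. Let $\bar A,\bar B$ be the images of the two sets of generators in $\Gamma/\Gamma_{\rm tor}\cong\mathbb Z^e$.

If $\bar A$ or $\bar B$ were a singleton, (E2) would make $s_i$ an integer multiple of $|H_i^\perp|=1/\#\Gamma_{\rm tor}$ for large $i$. This is impossible for a convergent sequence of distinct numbers. Since $\mathbb Z^e$ can be ordered,
$$\#(\bar A-\bar B)\ge\#\bar A+\#\bar B-1\ge3.$$
For large $i$, distinct elements of $\bar A-\bar B$ determine distinct cosets of $H_i$. It suffices to show that each such coset contributes at least $1-o(1)$ to $s_i$.

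Fix $\bar a\in\bar A$ and $\bar b\in\bar B$. Let $f_i'$ and $g_i'$ be the parts of the expansions belonging to these two classes. The set $S_i'=S(f_i',g_i')$ has measure at least $1$. By (E1) and (E2), it lies in the coset determined by $\bar a-\bar b$ and is $H_i^\perp$-periodic.

For $z\in S_i'$, restrict the polynomial $p_z$ of (2), formed from $f_i,g_i$, to $H_i^\perp$. Group its terms according to their classes in $\bar B$. Each class gives one character. For large $i$, the coefficient of the class $\bar b$ is
$$\langle f_i,\pi(z)g_i'\rangle=\langle f_i',\pi(z)g_i'\rangle\ne0.$$

The ratio of two of these characters corresponds to an element of $P_i/H_i$ coming from a nonzero element of the torsion-free group $\Gamma/\Gamma_{\rm tor}$. So the least order $N_i\in\mathbb N\cup\{\infty\}$ of such a ratio tends to infinity. The characters remain distinct on every subgroup of index less than $N_i$. Hence $p_z$ cannot vanish identically on a coset of such a subgroup.

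By Lemma 11, the zeros of $p_z$ have relative measure $O(1/N_i)$ in $H_i^\perp$, uniformly in $z$. Therefore $|S(f_i,g_i)\cap S_i'|\ge1-o(1)$. Summing over three cosets gives $\lim s_i\ge3$. ∎
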